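\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsthm,times,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
{\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbf{k}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Nash blowup fails to resolve normal surface singularities]{Non-normalized Nash blowup fails to resolve\\ isolated double points and rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Key words}: Nash blowup, resolution of singularities, normal surfaces, hypersurface singularities.}

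\begin{abstract}
Over any field of characteristic zero and in every dimension at least two, we give an explicit isolated hypersurface double point all of whose iterated Nash blowups are singular. We also give a weighted homogeneous normal surface in three-space, and rational surface singularities of every multiplicity at least three, with the same property.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\K$ be a field of characteristic zero and let $X\subseteq\mathbb A^n_\K$ be a variety of dimension $d$. Assigning to a smooth point its tangent space defines the Gauss map
\[
X\setminus\operatorname{Sing}(X)\to\operatorname{Grass}(d,n),\qquad x\mapsto T_xX .
\]
The \emph{Nash blowup} of $X$ is the closure $X^*\subseteq X\times \operatorname{Grass}(d,n)$ of the graph of this map, together with its projection to $X$. Normalizing $X^*$ gives the \emph{normalized Nash blowup}. We say that $X$ is \emph{resolved by Nash blowups} if some term of the sequence $X,X^*,X^{**},\dots$ is smooth.

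Semple and Nash asked whether every variety is resolved in this way \cite{Se54,Sp90}. This is so for curves \cite{Nob75}, for the surfaces $z^r=x^py^q$ \cite{Reb}, and for further families of toric surfaces \cite{DS}. For toric varieties there are also uniformization results along certain valuations \cite{GoTe14,DuarSurf}. For the normalized Nash blowup of complex surfaces the answer is affirmative, by a theorem of Spivakovsky \cite{Sp90} that builds on \cite{GS1,GS2,Hi83}.

Castillo, Duarte, Leyton-\'Alvarez and Liendo answered both versions of the question negatively in dimension at least four \cite{CDLAL}; see \cite{CDLLcomp,LPR} for more examples. They later found a non-normal toric threefold that is isomorphic to an open subset of its second Nash blowup \cite{CDLL3d}. This threefold lies in $\mathbb A^6$ and is singular in codimension one. The case of surfaces is left open in \cite{CDLL3d,CDLLcomp}, where extensive computations in favor of an affirmative answer are reported.

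We show that the answer is negative for surfaces, and that it remains negative for normal surfaces with very mild singularities.

\begin{theorem*}
Over any field of characteristic zero, none of the following normal affine varieties is resolved by Nash blowups.
\begin{enumerate}[\rm(i)]
\item For every $d\geq2$, the hypersurface in $\mathbb A^{d+1}$ given by
\[
z_1^2+\dots+z_{d-1}^2=y^{16}+x^{129}y^4-x^{170}y,
\]
whose only singular point is a double point at the origin.
\item The weighted homogeneous surface $y^{44}=z^4-x^{170}z$ in $\mathbb A^3$, whose only singular point is the origin.
\item For every $r\geq3$, the surface defined in \eqref{eq:rational} below, whose only singular point is a rational singularity of multiplicity $r$.
\end{enumerate}
\end{theorem*}

Since curves are resolved, (i) covers all dimensions in which a counterexample can exist. In each of them the multiplicity, the embedding dimension and the dimension of the singular locus are as small as possible. For $d=3$ and $\K=\mathbb C$ the singularity in (i) is an isolated compound Du Val point, hence terminal \cite[Theorem~1.1]{Reid}. The singularities in (iii) are sandwiched, so the normalizations in Spivakovsky's theorem cannot be omitted even for the class to which his proof reduces. Among rational surface singularities, the only multiplicity that we leave undecided is two.

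The proof has two ingredients. The first is a non-normal toric surface that is isomorphic to an open subset of its $27$th Nash blowup. The idea of looking for such a loop is taken from \cite{CDLAL,CDLL3d}, and we verify ours using the combinatorial description of \cite{GS1,GrMi12,GoTe14}. The second ingredient takes us out of the toric setting. The loop determines a real valuation, and we show that only a finite amount of precision, measured by this valuation, is lost in the whole infinite sequence of Nash blowups. Hence a surface that is close enough to a toric surface entering the loop follows the loop forever. Comparing a variety with a toric one along a valuation is in the spirit of Teissier's overweight deformations \cite{Te14}, although we use no result of that theory. All computations can be checked by hand.

\section{The Nash blowup in affine charts}

The Nash blowup does not depend on the embedding, since it is the closure of the smooth locus in the Grassmannian of rank $d$ quotients of $\Omega_X$. It commutes with \'etale base change and with taking the product with a smooth variety. In particular, if an open subset of an iterated Nash blowup of $X$ is not resolved by Nash blowups, then neither is $X$.

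Let $R$ be a finitely generated domain of dimension $d$ over $\K$, and let $x_1,\dots,x_d\in R$ be algebraically independent. The derivations $\partial/\partial x_i$ extend uniquely to the fraction field of $R$. We call
\[
R'=R\left[\,\partial f/\partial x_i \mid f\in R,\ 1\leq i\leq d\,\right]
\]
the \emph{chart} of $R$ with respect to $(x_1,\dots,x_d)$. By the Leibniz rule it is enough to differentiate a set of generators. The variety $\Spec R'$ is an open subset of the Nash blowup of $\Spec R$. Indeed, if $R=\K[x_1,\dots,x_d,f_1,\dots,f_s]$, then the tangent space at a general point is the row space of the matrix $(\,\mathrm{Id}\mid \partial f_j/\partial x_i\,)$, so the $\partial f_j/\partial x_i$ are the coordinates of the Gauss map in a standard affine open subset of the Grassmannian. Taking $n$ successive charts with respect to the same $x_i$ amounts to adjoining all partial derivatives of the $f_j$ of order at most $n$.

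Now let $M=\Z^2$. By a semigroup we mean a submonoid $S\subseteq M$, not necessarily finitely generated. Its algebra $\K[S]$ has basis $\chi^m$, $m\in S$, and $\langle\cdots\rangle$ denotes the semigroup generated by a list of vectors. For linearly independent $a,b\in S$, let $\cN_{a,b}(S)$ be the semigroup generated by
\[
S\ \cup\ \{m-a\mid m\in S\setminus\Q b\}\ \cup\ \{m-b\mid m\in S\setminus\Q a\}.
\]
It is enough to let $m$ run through a generating set of $S$. Adjoining to $\K[S]$ all partial derivatives with respect to $(\chi^a,\chi^b)$ gives $\K[\cN_{a,b}(S)]$. For finitely generated $S$ this recovers the description of the Nash blowup in \cite{GrMi12,GoTe14}. The operations $\cN_{a,b}$ preserve inclusions and are compatible with automorphisms of $M$.

Instead of listing generators at each step, we will keep track of a lower and an upper bound. Let $a,g_1,g_2,g_3\in M$ be nonzero and put $G=(g_1,g_2,g_3)$. Let $S^-(a;G)=\langle a,g_1,g_2,g_3\rangle$, and let $S^+(a;G)$ be the set of vectors
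\begin{equation}\label{eq:upper}
n_1g_1+n_2g_2+n_3g_3-na\qquad(n_i\in\Z_{\geq0},\ n\in\Z)
\end{equation}
such that either $n\leq0$, or at least two of the $n_i$ are positive and $n<n_1+n_2+n_3$. This set is a semigroup. We say that $S$ has \emph{type} $(a;G)$ if $S^-(a;G)\subseteq S\subseteq S^+(a;G)$. The order of the entries of $G$ is irrelevant.

\begin{lemma}\label{lem:step}
Let $S$ have type $(a;G)$ and let $b\notin\Q a$ be an entry of $G$, called the pivot. Let $G'$ be obtained from $G$ by keeping $b$ and replacing each of the other two entries $g$ by
\begin{equation}\label{eq:rule}
g'=\begin{cases} g-b&\text{if } g\notin\Q a,\\ g-a&\text{if } g\in\Q a.\end{cases}
\end{equation}
If the entries of $G'$ are nonzero, then $\cN_{a,b}(S)$ has type $(a;G')$.
\end{lemma}

\begin{proof}
The lower bound follows from the definition of $\cN_{a,b}$. For the upper bound, say $b=g_1$, and write $m\in S$ as in \eqref{eq:upper}. It suffices to show that $S^+(a;G')$ contains $m-a$ if $m\notin\Q b$, and $m-b$ if $m\notin\Q a$. If $n_2=n_3=0$, then $m$ and these differences lie in $\langle a,b\rangle$.

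Otherwise write $n_2+n_3=\lambda+\mu>0$, where $\lambda$ is the contribution of the entries lying in $\Q a$. Then $n\leq n_1+\lambda+\mu-1$ and
\[
m=(n_1+\mu)b+n_2g_2'+n_3g_3'-(n-\lambda)a .
\]
If $m\notin\Q a$, then $n_1+\mu\geq1$. So each difference under consideration has the form $n_1'b+n_2g_2'+n_3g_3'-n'a$ with $n_1'\geq0$ and $n'\leq n_1'$. If $n_1'=0$, then $n'\leq0$. If $n_1'>0$, then two of $n_1',n_2,n_3$ are positive and $n'<n_1'+n_2+n_3$. In both cases the difference lies in $S^+(a;G')$.
\end{proof}

The next lemma replaces the vector $a$. It also closes the gap between the two bounds.

\begin{lemma}\label{lem:exchange}
Let $S$ have type $(a;b,u,g)$, with $a,b,u$ pairwise linearly independent, and suppose that $u+b-a\in S$. Put $c=u-b$ and $e=b-a$, and define $g'$ by \eqref{eq:rule}. Suppose that $u-a\notin\Q b$ and that none of $a,e,g'$ lies in $\Q c$. Then
\[
\cN_{c,\,c+e}\big(\cN_{a,b}(S)\big)=\langle e,\ c,\ a-c-e,\ g'-c-e\rangle .
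\]
\end{lemma}

\begin{proof}
Let $S_1=\cN_{a,b}(S)$ and let $S_2$ denote the right-hand side. The semigroup $S_1$ contains $c=u-b$, $c+e=u-a$, $a$, $g'$ and $c+2e=(u+b-a)-a$. The last three vectors are not in $\Q c$. Subtracting $c+e$ from them gives $S_2\subseteq\cN_{c,c+e}(S_1)$.

For the other inclusion let $T=\langle a,\,b-a,\,u-a,\,g-a\rangle$. By \eqref{eq:upper} we have $S\subseteq\langle a,b\rangle\cup(u+T)\cup(g+T)$. We claim that $S_1$ is generated by $a$, $b$ and a subset of $(c+T)\cup(g'+T)$. Let $\tau\in T$. The vectors $u+\tau-b$ and $u+\tau-a$ lie in $c+T$. Similarly $g+\tau-a\in g'+T$, and $g+\tau-b\in g'+T$ if $g\notin\Q a$. If $g\in\Q a$, then $g+\tau-b$ occurs only when $\tau\notin\Q a$. In that case $\tau=(b-a)+\tau'$ or $\tau=(u-a)+\tau'$ with $\tau'\in T$, and $g+\tau-b$ equals $g'+\tau'\in g'+T$ or $c+(g-a)+\tau'\in c+T$, respectively. This proves the claim.

The vectors $a,b,g'$ lie in $c+e+S_2$. The generators of $T$ are $a$, $e$, $c+e$ and one of $g'$, $g'+e$, so they lie in $e+S_2$. Hence each of the above generators $m\neq c$ of $S_1$ lies in $c+e+S_2$, and so $m$, $m-c$ and $m-c-e$ belong to $S_2$. The generator $c$ contributes only $c$ and $0$.
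\end{proof}

\begin{remark}\label{rem:automatic}
The hypothesis $u+b-a\in S$ holds whenever $S$ results from Lemma~\ref{lem:step} with pivot $b$ or $u$. Indeed, the previous semigroup then contains $u+b$, which is not proportional to the pivot.
\end{remark}

\section{Proof of the Theorem}

\subsection{A toric loop}

Let $\Sigma\subset M$ be the semigroup generated by the columns of the matrix $B$, and let $U$ be the automorphism of $M$ of determinant $-1$, where
\[
B=\begin{bmatrix}3&896&616&1626\\0&57&39&103\end{bmatrix},\qquad
U=\begin{bmatrix}-7991&126108\\32&-505\end{bmatrix}.
\]

\begin{proposition}\label{prop:loop}
A sequence of $27$ operations $\cN_{a,b}$ transforms $\Sigma$ into $U\Sigma$. In particular, the $27$th Nash blowup of the surface $\Spec\K[\Sigma]$ has an open subset isomorphic to $\Spec\K[\Sigma]$.
\end{proposition}

\begin{proof}
Let $a=(3,0)$. We apply Lemma~\ref{lem:step} twenty-five times. Row $n$ of the following table gives the triple $G$ after $n$ steps, the next pivot in boldface, and the number of consecutive steps with that pivot. The last column is used after the proof.
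\[
\begin{array}{r|ccc|c|r}
n&&G&&\text{steps}&w(\text{pivot})<\\ \hline
0&\mathbf{(616,39)}&(896,57)&(1626,103)&1&10355.1\\
1&(616,39)&\mathbf{(280,18)}&(1010,64)&2&4775.0\\
3&\mathbf{(56,3)}&(280,18)&(450,28)&5&805.2\\
8&(56,3)&\mathbf{(0,3)}&(170,13)&1&749.2\\
9&(56,0)&\mathbf{(0,3)}&(170,10)&3&749.2\\
12&(47,0)&(0,3)&\mathbf{(170,1)}&1&419.8\\
13&(44,0)&\mathbf{(-170,2)}&(170,1)&1&329.5\\
14&(41,0)&(-170,2)&\mathbf{(340,-1)}&3&90.3\\
17&(32,0)&\mathbf{(-1190,5)}&(340,-1)&1&58.6\\
18&(29,0)&(-1190,5)&\mathbf{(1530,-6)}&1&31.7\\
19&(26,0)&\mathbf{(-2720,11)}&(1530,-6)&1&27.0\\
20&(23,0)&(-2720,11)&\mathbf{(4250,-17)}&5&4.8\\
25&(8,0)&(-23970,96)&(4250,-17)&&
\end{array}
\]
Now take $b=(-23970,96)$, $u=(4250,-17)$ and $g=(8,0)$ in Lemma~\ref{lem:exchange}. Then $c=(28220,-113)$, $e=(-23973,96)$ and $g'=(5,0)$. The hypotheses hold by Remark~\ref{rem:automatic}, because $b,u,c\notin\Q a$ and
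\[
\det(b\ \,u)=-510,\qquad \det(b\ \ u-a)=-222,\qquad \det(e\ \,c)=-171 .
\]
After these two further steps we obtain the semigroup generated by the columns of
\[
\begin{bmatrix}-23973&28220&-4244&-4242\\96&-113&17&17\end{bmatrix}=UB.\qedhere
\]
\end{proof}

Let $\rho$ be the positive eigenvalue of $U$. It satisfies $\rho^2+8496\rho=1$, so it is irrational and $0<\rho<1/8496$. Define $w\colon M\to\mathbb R$ by
\[
w(i,j)=i+\frac{7991+\rho}{32}\,j .
\]
Then $w$ is injective and $w\circ U=\rho w$. Since $w$ is positive on $\Sigma\setminus\{0\}$, it is positive on $U^j\Sigma\setminus\{0\}$ for all $j$.

We say that a type \emph{leads to the loop} if one fixed finite sequence of operations $\cN_{a,b}$ can be applied to every semigroup of that type and transforms each of them into $U\Sigma$. We continue such a sequence with the images under $U,U^2,\dots$ of the $27$ pairs of Proposition~\ref{prop:loop}. This gives an infinite sequence of pairs $(a_i,b_i)_{i\geq0}$. Each semigroup met along the way is contained in some $U^j\Sigma$, so $w$ is positive on its nonzero elements. The \emph{cost} of the type, with respect to the chosen sequence, is
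\[
\sum_{i\geq0}\max\{w(a_i),w(b_i)\}.
\]
It is finite because $\rho<1$.

The proof of Proposition~\ref{prop:loop} shows that the types in rows $12$ and $17$ lead to the loop. The contribution of each of the first $25$ steps is bounded in the last column of the table, and the final two steps contribute less than $3.1$ and $1.8$. These $27$ contributions add up to less than $30000$, so all later ones add up to less than $30000\rho/(1-\rho)<3.6$. Therefore
\begin{equation}\label{eq:cost}
\text{row $12$ has cost less than $1200$,}\qquad\text{row $17$ has cost less than $150$.}
\end{equation}

\subsection{Stability of the loop}

Let $\cF$ be the field of formal series $\sum_{m\in M}\alpha_m\chi^m$, with $\alpha_m\in\K$, that have only finitely many terms with $w(m)$ below any given bound. It is complete for the valuation $v(\sum\alpha_m\chi^m)=\min\{w(m)\mid\alpha_m\neq0\}$. Put $I_C=\{f\in\cF\mid v(f)\geq C\}$, and let $\cO=I_0$ be the valuation ring.

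If $x=\chi^a$ and $y=\chi^b$ with $a,b$ linearly independent, then the partial derivatives $\partial_x,\partial_y$ act termwise on $\cF$. They lower $v$ by at most $w(a)$ and $w(b)$, respectively. On a subfield algebraic over $\K(x,y)$ they agree with the derivations of Section~1.

\begin{proposition}\label{prop:stable}
Suppose that the type $(a;G)$ leads to the loop with cost less than $C$. Let $R\subset\cF$ be a finitely generated $\K$-algebra of dimension two such that
\begin{equation}\label{eq:close}
\K[S^-(a;G)]\subseteq R+I_C\qquad\text{and}\qquad R\subseteq\K[S^+(a;G)]+I_C .
\end{equation}
Then $\Spec R$ is not resolved by Nash blowups.
\end{proposition}

\begin{proof}
Put $S_0^\pm=S^\pm(a;G)$ and $C_0=C$, and define
\[
S^\pm_{i+1}=\cN_{a_i,b_i}(S^\pm_i),\qquad C_{i+1}=C_i-\max\{w(a_i),w(b_i)\}.
\]
Then $C_i>0$ and $\K[S_i^-]\subseteq\K[S_i^+]\subseteq\cO$ for all $i$. We construct algebras $R=R_0\subseteq R_1\subseteq\cdots$, each a chart of the previous one, such that
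\begin{equation}\label{eq:induction}
\K[S_i^-]\subseteq R_i+I_{C_i}\qquad\text{and}\qquad R_i\subseteq\K[S_i^+]+I_{C_i}.
\end{equation}
In particular $R_i\subseteq\cO$.

Suppose that $R_i$ has been constructed. Let $x=\chi^{a_i}$ and $y=\chi^{b_i}$, and choose $x_i,y_i\in R_i$ congruent to $x,y$ modulo $I_{C_i}$. The derivations $\partial_x,\partial_y$ send $I_{C_i}$ into $I_{C_{i+1}}$. Hence
\[
J=\begin{bmatrix}\partial_xx_i&\partial_xy_i\\ \partial_yx_i&\partial_yy_i\end{bmatrix}
\]
is congruent to the identity modulo $I_{C_{i+1}}$, and so is its inverse. In particular $x_i,y_i$ are algebraically independent. Let $R_{i+1}$ be the chart of $R_i$ with respect to $(x_i,y_i)$. The fraction field of $R_i$ is algebraic over $\K(x_i,y_i)$, so the chain rule gives
\[
\begin{bmatrix}\partial f/\partial x_i\\ \partial f/\partial y_i\end{bmatrix}=J^{-1}\begin{bmatrix}\partial_xf\\ \partial_yf\end{bmatrix}\qquad(f\in R_i).
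\]
Suppose that $f\in R_i$ and $p\in\K[S_i^+]$ are congruent modulo $I_{C_i}$. Since $\partial_xp,\partial_yp\in\K[S^+_{i+1}]\subseteq\cO$, we get
\[
\partial f/\partial x_i\equiv\partial_xp,\qquad \partial f/\partial y_i\equiv\partial_yp\pmod{I_{C_{i+1}}}.
\]
By \eqref{eq:induction}, every $f\in R_i$ and every $p\in\K[S_i^-]$ occurs in such a pair. As $I_{C_{i+1}}$ is an ideal of $\cO$, this proves \eqref{eq:induction} for $i+1$.

Suppose now that the $n$th Nash blowup of $\Spec R$ is smooth. Then all later Nash blowups are isomorphisms, so $\Spec R_i\to\Spec R_n$ is an open immersion for $i\geq n$. Thus the localizations of these $R_i$ at the primes $\{v>0\}$ are all equal to one Noetherian local ring contained in $\cO$. Its maximal ideal is finitely generated, so $v$ has a positive lower bound on it. But $C_i>w(a_i)$, so the values $v(x_i)=w(a_i)$ are positive and tend to zero. This is a contradiction.
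\end{proof}

For each surface in the theorem, we now find a chart of an iterated Nash blowup that satisfies \eqref{eq:close}. We write $t=\chi^{(1,0)}$, so that $v(t)=1$, and begin with the shortest case.

\subsection{The weighted homogeneous surface}

The polynomial $y^{44}-z^4+x^{170}z$ is homogeneous for the weights $(33,170,1870)$ of $(x,y,z)$. It is irreducible by Eisenstein's criterion at $z$, and its only critical point is the origin. Hence the surface in (ii) is normal.

Let $a=(3,0)$ and $b=(170,1)$. Put $x=\chi^a=t^3$, $y=\chi^b$ and $\omega=y^{44}t^{-680}$. Then $v(y)<420$ and $v(\omega)>17700$. Let $\eta=\omega/3+\cdots\in\omega\Q[[\omega]]$ be the solution of $(1+\eta)^4-(1+\eta)=\omega$. Then $z=t^{170}(1+\eta)$ satisfies $z^4-x^{170}z=y^{44}$. So $\K[x,y,z]\subset\cF$ is the coordinate ring of the surface, and
\[
z\equiv t^{170}+\tfrac13x^{-170}y^{44}\pmod{I_{35000}}.
\]
Taking $41$ charts with respect to $(x,y)$ gives $R=\K[x,y,\partial_x^i\partial_y^jz\mid i+j\leq41]$. The corresponding derivatives of the error term lie in $I_{1200}$, and so do those of $x^{-170}y^{44}$ with $j=0$. Note that $t^{170}=x^{170/3}$ and $3b-170a=(0,3)$. Hence, modulo $I_{1200}$, the generator $\partial_x^i\partial_y^jz$ is a nonzero multiple of the monomial with exponent
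\[
(47,0)+(41-i)a\quad\text{if }j=0,\qquad (0,3)+(41-j)b-ia\quad\text{if }j\geq1 .
\]
Let $G$ be the triple in row $12$. These exponents lie in $S^+(a;G)$ because $i\leq 41-j$, and they include $(47,0)$ and $(0,3)$. So \eqref{eq:close} holds with $C=1200$. Now \eqref{eq:cost} and Proposition~\ref{prop:stable} prove (ii).

\subsection{The double points}

Let $f=y^{16}+x^{129}y^4-x^{170}y$. Its three exponents are affinely independent, so $f=xf_x=yf_y=0$ has no solution with $xy\neq0$. Moreover $f(0,y)=y^{16}$ and $f_y(x,0)=-x^{170}$. Hence the origin is the only singular point of the hypersurface $X_d$ in (i). This hypersurface is irreducible, because $f-z_2^2-\dots-z_{d-1}^2$ is not a square. It is normal by Serre's criterion.

We first treat $d=2$, writing $z=z_1$. Let $a=(3,0)$ and $b=(340,-1)$, and put
\[
x=\chi^a=t^3,\qquad q=\chi^b,\qquad \sigma=x^{35},\qquad \omega=t^{469}q^{-2}.
\]
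Then $90<v(q)<90.3$ and $v(\omega)>288$. Let $H(\eta)=(1+\eta)^4-(1+\eta)+\sigma(1+\eta)^{16}$. By the formal implicit function theorem, the equation $4H(\eta)=\omega H'(\eta)^2$ has a solution $\eta\in\Q[[\sigma,\omega]]$ with $\eta\equiv\frac34\omega$ modulo $(\sigma,\omega^2)$. Put
\[
y=t^{41}(1+\eta),\qquad z=\frac{t^{510}H'(\eta)}{2q}=\tfrac12\,t^{41}q\,\omega H'(\eta).
\]
We have $f(x,y)=t^{551}H(\eta)=z^2$ and $f_y(x,y)=t^{510}H'(\eta)=2zq$. In particular $q$ is algebraic over $\K(x,y)$, so $x,y$ are algebraically independent. Thus $\K[x,y,z]\subset\cF$ is the coordinate ring of $X_2$, and $q=\partial z/\partial y$.

The chart with respect to $(x,y)$ is $R_1=\K[x,y,z,p,q]$, where $p=\partial z/\partial x$. We now pass to the coordinates $(x,q)$ and to the Legendre transform $Z=z-qy$. Since $dZ=p\,dx-y\,dq$, in these coordinates $R_1=\K[x,q,Z,\partial_xZ,\partial_qZ]$. Three further charts with respect to $(x,q)$ give
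\[
R=\K[x,q,\partial_x^i\partial_q^jZ\mid i+j\leq4].
\]
Expanding $Z=t^{41}q\,\big(\frac12\omega H'(\eta)-1-\eta\big)$ in powers of $\omega$, we find
\begin{equation}\label{eq:Z}
Z\equiv t^{41}q\,\Phi_0(\sigma)+t^{510}q^{-1}\Phi_1(\sigma)\pmod{I_{700}},
\end{equation}
where $\Phi_0,\Phi_1\in\Q[[\sigma]]$ have constant terms $-1$ and $3/4$. The derivatives of order at most four of the error term lie in $I_{150}$.

Let $G$ be the triple in row $17$, and let $i+j\leq4$. The operator $\partial_x^i\partial_q^j$ kills the first summand of \eqref{eq:Z} if $j\geq2$. The exponents that it produces from the first summand (for $j\leq1$) and from the second summand lie, respectively, in
\[
(32,0)+(1-j)b+(3-i)a+\langle a\rangle\qquad\text{and}\qquad(-1190,5)+(4-j)b-ia+\langle a\rangle .
\]
All of them belong to $S^+(a;G)$. This gives the second inclusion in \eqref{eq:close} for $C=150$.

The second summand contributes to $\partial_x^3\partial_qZ$ a series of value $501-2v(q)>150$. So, modulo $I_{150}$, the elements $\partial_x^3\partial_qZ$ and $\partial_q^4Z$ are $\chi^{(32,0)}$ and $\chi^{(-1190,5)}$ times units of $\Q[[\sigma]]$. Since $\sigma\in R$, we can invert these units modulo $I_{150}$ by elements of $R$. Together with $x,q\in R$, this gives the first inclusion in \eqref{eq:close}. By \eqref{eq:cost} and Proposition~\ref{prop:stable}, $\Spec R$ is not resolved by Nash blowups. Hence neither are $\Spec R_1$ and $X_2$.

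Now let $d\geq3$. Put $s_i=z_i/z_1$ and $Q=1+s_2^2+\dots+s_{d-1}^2$, so that $Qz_1^2=f$. The chart of $X_d$ with respect to $(x,y,z_2,\dots,z_{d-1})$ is
\[
A=\K[x,\,y,\,z_1,\,f_x/z_1,\,f_y/z_1,\,s_2,\dots,s_{d-1}].
\]
The algebra $D=\K[s_2,\dots,s_{d-1},s^{\pm1}]/(s^2-Q)$ is \'etale over $\K[s_2,\dots,s_{d-1}]$. None of $f$, $Q$, $fQ$ is a square in $\K(x,y,s_2,\dots,s_{d-1})$, so $s$ and $z=sz_1$ generate an extension of degree four of this field. Inside that extension, using $z^2=f$, we have
\[
A\otimes_{\K[s_2,\dots,s_{d-1}]}D=A[s^{\pm1}]=\K[x,y,z,f_x/z,f_y/z]\otimes_\K D=R_1\otimes_\K D .
\]
Thus there is an \'etale morphism $\Spec R_1\times\Spec D\to X_d^*$, and $\Spec D$ is smooth. If $X_d$ were resolved by Nash blowups, the same would hold for $\Spec R_1$. This proves (i).

\subsection{The rational singularities}

Let $r\geq3$, $\ell=11593$ and $N=923\ell-56$. The surface in (iii) is the spectrum of
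\begin{equation}\label{eq:rational}
A=\K[x,y,\varphi_0,\dots,\varphi_{r-2}]\subset\K(x,y),\qquad \varphi_i=\frac{x^N}{y-ix^\ell}.
\end{equation}

\begin{lemma}
The surface $\Spec A$ is normal. It has exactly one singular point, which is rational of multiplicity $r$.
\end{lemma}

\begin{proof}
The generators satisfy
\[
y\varphi_i=x^N+ix^\ell\varphi_i,\qquad (i-j)\varphi_i\varphi_j=x^{N-\ell}(\varphi_i-\varphi_j).
\]
Modulo these relations, every polynomial in the generators is a $\K[x]$-linear combination of $1$ and the positive powers of $y,\varphi_0,\dots,\varphi_{r-2}$. These elements are linearly independent over $\K(x)$, by uniqueness of partial fractions. So the relations give a presentation of $A$, and $A/xA$ is the reduced ring of the $r$ coordinate axes in $\mathbb A^r$.

The open set $x\neq0$ is isomorphic to an open subset of the plane, and the Cartier divisor $x=0$ is smooth away from the origin. Hence $\Spec A$ is smooth away from the origin. It has depth two at the origin because $A/xA$ is reduced, so it is normal. A normal surface with a birational morphism to a smooth surface has rational singularities \cite[Proposition~1.2]{Lip}, and $(x,y)$ defines such a morphism. The relations have no linear terms, so the embedding dimension at the origin is $r+1$. For a rational surface singularity the multiplicity is the embedding dimension minus one \cite[Corollary~6]{Art}.
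\end{proof}

Consider the vectors
\[
a=(563,3),\quad b=(566,3),\quad \delta=(3566,19),\quad c_0=b+914\delta,\quad c_1=(4079,25)+914\delta .
\]

\begin{lemma}\label{lem:entry}
The type $(a;\delta,c_0,c_1)$ leads to the loop.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step} $914$ times with pivot $\delta$, which gives the triple $(\delta,b,(4079,25))$. Then apply it five times with pivot $b$, which gives $(u,b,g)$ with $u=(736,4)$ and $g=(1249,10)$. The values of $\det(a\ \cdot\,)$ on the successive triples are $(-1,\,i-923,\,i+924)$ for $0\leq i\leq914$, and then $(9i-1,\,-9,\,9i+1838)$ for $0\leq i\leq5$. So no entry ever lies in $\Q a$.

Next apply Lemma~\ref{lem:exchange}, with $c=(170,1)$, $e=(3,0)$ and $g'=(683,7)$. Its hypotheses hold by Remark~\ref{rem:automatic}, because $\det(b\ \,u)=56$, $\det(b\ \ u-a)=47$ and $a,e,g'\notin\Q c$. The result is $\langle(3,0),(170,1),(390,2),(510,6)\rangle$. Three applications of Lemma~\ref{lem:step}, with $(3,0)$ in the role of $a$ and with pivot $(170,1)$, bring it to the type in row $12$.
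\end{proof}

Put $h=c_0+c_1$. From $(4645,28)+1829\delta=11593a$ and $b-9\delta=-56a$ we get
\[
\delta=\ell a-h,\qquad c_0=Na-923h .
\]
Embed $A$ in $\cF$ by $x=\chi^a$ and $y=\chi^h$. Put $\zeta=\chi^\delta=x^\ell/y$ and $\psi=\chi^{c_0}=x^N/y^{923}$. Then $v(\zeta)>0$ and $\varphi_i=\psi y^{922}(1-i\zeta)^{-1}$.

Take $922$ charts with respect to $(x,y)$. The resulting algebra is generated by $x$, $y$ and the derivatives of the $\varphi_i$ of order at most $922$. All exponents of these derivatives lie in $c_0+T$, where $T=\langle a,\,h-a,\,\delta\rangle$. Up to nonzero constants, $\partial_y^{922}\varphi_0$ and $\partial_y^{922}\varphi_1$ are $\psi$ and $\psi(1-\zeta)^{-923}$. So we may take one more chart, with respect to $(x,\psi)$. Call it $R$, and let $G=(\delta,c_0,c_1)$.

The semigroup $S^+(a;G)$ contains $h$, $T$ and $c_0+T$. In the coordinates $(x,\psi)$, the derivatives of $y$ have exponents $c_1$ and $h-a$. The derivatives of a series with exponents in $c_0+T$ have exponents in $T$ or in $c_0-a+(T\setminus\{0\})$. All of these lie in $S^+(a;G)$, since adding $c_0-a$ to the three generators of $T$ gives $c_0$, $2c_0+c_1-2a$ and $c_0+\delta-a$. So the second inclusion in \eqref{eq:close} holds for every $C>0$.

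On the other hand, $R$ contains $x$, $\psi$ and $\partial_\psi y=-\chi^{c_1}/923$. Since $\psi\,\partial_\psi\zeta=\zeta/923$, it also contains
\[
\partial_\psi\big(\psi(1-\zeta)^{-923}\big)-1=(1-\zeta)^{-924}-1=924\,\zeta+\cdots .
\]
The monomial $\zeta$ is a power series in this element, so $\zeta\in R+I_C$ for every $C>0$. Thus the first inclusion in \eqref{eq:close} also holds for every $C>0$. Lemma~\ref{lem:entry} and Proposition~\ref{prop:stable} prove (iii), and the proof of the theorem is complete. \qed

\section{Remarks on the search for the examples}

The loop was found by following the analogy between Nash blowups and Euclidean division developed in \cite{GrMi12}. In rule \eqref{eq:rule}, a vector on the line $\Q a$ decreases only by $a$ at each step. It therefore survives while the other two vectors run through a long Euclidean algorithm. Lemma~\ref{lem:exchange} then replaces $a$ by a vector $e$ of much smaller weight, and a second Euclidean algorithm places a new vector on the line $\Q e$. For the process to close up, this new vector must be just long enough to last through the next round. In the table, the algorithm on $(57,39)=3\cdot(19,13)$ produces $(56,0)$, and the following $17$ steps reduce it to $(5,0)$, which is the required remainder. We have not tried to minimize the period or the exponents in the theorem.

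The normal surfaces were obtained by running these steps backwards. For instance, going back $n$ steps from row $12$ with pivot $(170,1)$ suggests the surfaces
\[
y^{3+n}=x^{123-3n}z\,(z^3-x^{47+3n}),
\]
and for $n=41$ the singularity becomes isolated. The semigroup $\langle(3,0),(47,0),(0,3),(170,1)\rangle$ of row $12$ also shows that a toric surface whose normalization is $\mathbb A^2$ need not be resolved by Nash blowups.

Our surfaces include double points and rational singularities, but none is a rational double point. We do not know whether all rational double points, or all two-dimensional quotient singularities, are resolved by Nash blowups. The method also gives no information on the normalized Nash blowup, since normalization does not preserve the bounds \eqref{eq:close}.

\begin{thebibliography}{CDLAL25b}

\bibitem[Art66]{Art}
M. Artin. On isolated rational singularities of surfaces. \emph{Amer. J. Math.}, 88:129--136, 1966.

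\bibitem[CDLAL25a]{CDLL3d}
F. Castillo, D. Duarte, M. Leyton-\'Alvarez, and A. Liendo. Non-normalized Nash blowup fails to resolve singularities in dimension three. arXiv:2511.01772, 2025.

\bibitem[CDLAL25b]{CDLLcomp}
F. Castillo, D. Duarte, M. Leyton-\'Alvarez, and A. Liendo. On a computational approach to the Nash blowup problem. arXiv:2511.17862, 2025.

\bibitem[CDLAL26]{CDLAL}
F. Castillo, D. Duarte, M. Leyton-\'Alvarez, and A. Liendo. Nash blowup fails to resolve singularities in dimensions four and higher. \emph{Ann. of Math. (2)}, 203(2):677--694, 2026.

\bibitem[DS25]{DS}
D. Duarte and J. Snoussi. Nash blowups of normal toric surfaces: the case of one and two segments. \emph{Beitr. Algebra Geom.}, published online, 2025. arXiv:2410.15561.

\bibitem[Dua14]{DuarSurf}
D. Duarte. Nash modification on toric surfaces. \emph{Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat.}, 108(1):153--171, 2014.

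\bibitem[GM12]{GrMi12}
D. Grigoriev and P. D. Milman. Nash resolution for binomial varieties as Euclidean division. A priori termination bound, polynomial complexity in essential dimension 2. \emph{Adv. Math.}, 231(6):3389--3428, 2012.

\bibitem[GPT14]{GoTe14}
P. D. Gonz\'alez P\'erez and B. Teissier. Toric geometry and the Semple-Nash modification. \emph{Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat.}, 108(1):1--48, 2014.

\bibitem[GS77]{GS1}
G. Gonzalez-Sprinberg. \'Eventails en dimension 2 et transform\'e de Nash. \emph{Publications du Centre de Math\'ematiques de l'E.N.S.}, 1--68, 1977.

\bibitem[GS82]{GS2}
G. Gonzalez-Sprinberg. R\'esolution de Nash des points doubles rationnels. \emph{Ann. Inst. Fourier (Grenoble)}, 32(2):111--178, 1982.

\bibitem[Hir83]{Hi83}
H. Hironaka. On Nash blowing-up. In \emph{Arithmetic and geometry, Vol. II}, Progr. Math. 36, 103--111. Birkh\"auser, 1983.

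\bibitem[Lip69]{Lip}
J. Lipman. Rational singularities, with applications to algebraic surfaces and unique factorization. \emph{Publ. Math. IH\'ES}, 36:195--279, 1969.

\bibitem[LPR26]{LPR}
A. Liendo, A. J. Palomino, and G. Rodr\'iguez. A one-step counterexample to the normalized Nash blowup conjecture. arXiv:2604.07519, 2026.

\bibitem[Nob75]{Nob75}
A. Nobile. Some properties of the Nash blowing-up. \emph{Pacific J. Math.}, 60(1):297--305, 1975.

\bibitem[Reb77]{Reb}
V. Rebassoo. \emph{Desingularization properties of the Nash blowing-up process}. Ph.D. dissertation, University of Washington, 1977.

\bibitem[Rei83]{Reid}
M. Reid. Minimal models of canonical 3-folds. In \emph{Algebraic varieties and analytic varieties}, Adv. Stud. Pure Math. 1, 131--180. North-Holland, 1983.

\bibitem[Sem54]{Se54}
J. G. Semple. Some investigations in the geometry of curve and surface elements. \emph{Proc. London Math. Soc. (3)}, 4:24--49, 1954.

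\bibitem[Spi90]{Sp90}
M. Spivakovsky. Sandwiched singularities and desingularization of surfaces by normalized Nash transformations. \emph{Ann. of Math. (2)}, 131(3):411--491, 1990.

\bibitem[Tei14]{Te14}
B. Teissier. Overweight deformations of affine toric varieties and local uniformization. In \emph{Valuation theory in interaction}. Eur. Math. Soc., 2014. arXiv:1401.5204.

\end{thebibliography}

\end{document}
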